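\documentclass[a4paper, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsfonts}
\usepackage{enumerate}
\usepackage[hmargin=2cm, vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\title[The Baum-Connes conjecture and polynomial growth]{Torsion and the Baum-Connes conjecture for quantum groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
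\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CI}{\mathcal{CI}}
\newcommand{\CT}{\widetilde{\mathcal{C}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kk}{\mathfrak{k}}

\begin{document}

\begin{abstract}
We prove the Baum-Connes conjecture with coefficients for every finitely generated discrete quantum group of polynomial growth, and we show that such a quantum group has only finitely many torsion actions up to Morita equivalence. It follows that its C*-algebra satisfies the UCT and is quasidiagonal. We also prove that the strong Baum-Connes property holds in the torsion-free case, that its usual quantum formulation is false for finite cyclic groups, and that a corrected formulation holds whenever the growth is polynomial.
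\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Baum-Connes conjecture for discrete quantum groups. For ordinary groups, much of the strength of the conjecture comes from the fact that it can be deduced from very coarse information. By the theorem of N. Higson and G. Kasparov \cite{HK}, it holds for instance for every amenable group, and nothing else has to be known about the group.

The quantum version rests on the work of R. Meyer and R. Nest \cite{MN1}. R. Meyer proposed in \cite{Me} to replace finite subgroups by the finite-dimensional ergodic actions of the compact dual, called \emph{torsion actions}. The resulting assembly map was constructed by Y. Arano and A. Skalski \cite{AS}, see also \cite{DMN}. The conjecture was proved for duals of compact connected groups by R. Meyer and R. Nest \cite{MN2}, for free orthogonal quantum groups and quantum automorphism groups by C. Voigt \cite{Vo1, Vo2}, and for free unitary quantum groups by R. Vergnioux and C. Voigt \cite{VV}. A. Freslon and R. Martos \cite{FM} then classified the torsion of free wreath products, and showed that $\G\wr_{\ast}S_{N}^{+}$ inherits the strong Baum-Connes property from a torsion-free $\G$. Twists of torsion-free groups by $3$-cocycles are treated in \cite{AKK}. Each of these results starts from an explicit description of the representation category. As pointed out in \cite{AS}, there has been no method which applies to a general class of quantum groups.

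Our aim is to prove the conjecture from a hypothesis on the fusion rules and dimensions alone, namely \emph{polynomial growth} in the sense of R. Vergnioux \cite{Ve}. By \cite{Ve, BV}, this is equivalent to amenability together with the property of rapid decay. The main result, Theorem \ref{thm:main}, states that \emph{every finitely generated discrete quantum group of polynomial growth satisfies the Baum-Connes conjecture with coefficients}, whatever its torsion. Examples include the duals of all compact Lie groups, connected or not, and of the half-liberated orthogonal groups \cite{BV2} and their closed quantum subgroups. We obtain from it the UCT, the quantum Rosenberg conjecture of \cite{AS} and the Kadison-Kaplansky conjecture for this class. Growth is measured with quantum dimensions, so the $q$-deformations with $\vert q\vert\neq 1$ are not covered, and we make no claim about general amenable quantum groups. The proof has two parts:
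\begin{itemize}
\item The first one extracts a classical group from the growth condition. We show that up to Morita equivalence, the representation category either is graded by an infinite virtually nilpotent group, or embeds into a twisted product of a fusion category and the dual of a simply connected compact Lie group. The starting point is N. Ozawa's entropy argument \cite{Oz}, which we run in the Drinfeld center. It produces non-split extensions of the unit object, and the braiding of these extensions produces the Lie group.
\item The second one is an induction on the order of growth, carried out in the KK-theory of tensor categories of Y. Arano, K. Kitamura and Y. Kubota \cite{AKK}. Even for groups, the conjecture does not formally pass to finite extensions, so no finite piece can be discarded along the way. In particular the outer automorphisms of the Lie group must be taken into account, and this requires an equivariant refinement of Steinberg's basis for the K-theory of the flag manifold.
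\end{itemize}

The paper is organized as follows. Section \ref{sec:preliminaries} collects the background on tensor categories and equivariant KK-theory. In Section \ref{sec:structure} we establish the alternative above (Theorem \ref{thm:dichotomy}), and deduce that there are only finitely many torsion actions up to equivariant Morita equivalence (Theorem \ref{thm:torsion}). Section \ref{sec:bc} contains the proof of the conjecture and its consequences. We prove there the strong Baum-Connes property, as defined in \cite{Me, FM}, in the torsion-free case. In general we prove it with a larger class of generators (Theorem \ref{thm:B}). Proposition \ref{prop:counterexample} shows that this change is unavoidable, since the original property fails for $\Z/2\Z$ and for the quantum reflection groups.

\section{Preliminaries}\label{sec:preliminaries}

We refer to \cite{NT} for compact quantum groups and C*-tensor categories, and to \cite{EGNO} for the algebraic background. By a \emph{category} we mean a strict rigid C*-tensor category $\CC$ with simple unit $\one$ and countable set $\Irr(\CC)$ of classes of irreducible objects. It is a \emph{fusion category} if $\Irr(\CC)$ is finite. \emph{Subcategories} are full and closed under sums, subobjects, tensor products and conjugates. We write $d$ for the intrinsic dimension and $\Tr_{x} : \CC(a\otimes x, a'\otimes x)\to\CC(a, a')$ for the partial trace, and we set $\tr_{x} = \Tr_{x}/d(x)$.

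For a finite set $E\subset\Irr(\CC)$, put $\vert E\vert = \sum_{y\in E}d(y)^{2}$. Let $E\cdot x$ be the set of irreducible constituents of the objects $y\otimes x$ with $y\in E$. Then
\begin{equation}\label{eq:volume}
\vert E\vert\leqslant\vert E\cdot x\vert\leqslant d(x)^{2}\vert E\vert,
\end{equation}
and similarly on the left. The second inequality is clear. The first one follows from Frobenius reciprocity, which gives $d(x)\vert E\vert = \sum_{y\in E}\sum_{z\in E\cdot x}d(y)d(z)\dim\CC(y, z\otimes\overline{x})\leqslant d(x)\vert E\cdot x\vert$.

\begin{de}
Assume that $\CC$ is generated by a self-conjugate object $u$ containing $\one$, and let $B_{n}$ be the set of irreducible constituents of $u^{n} = u^{\otimes n}$. We say that $\CC$ has \emph{polynomial growth of order at most $D$} if $\vert B_{n}\vert = O(n^{D})$. A discrete quantum group $\widehat{\G}$ has polynomial growth if $\Rep(\G)$ has.
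\end{de}

This does not depend on $u$, and finite generation is part of the definition. If $\widehat{\G}$ has polynomial growth, then $\G$ is of Kac type and coamenable \cite{Ve, BV}. If $K$ is a compact Lie group, then $\vert B_{n}\vert\asymp n^{\dim K}$ in $\Rep(K)$ by \cite{BV, DPR}.

A \emph{grading} of $\CC$ by a group $\Gamma$ is a \emph{surjective} map $\deg : \Irr(\CC)\to\Gamma$ such that $\deg z = \deg x\deg y$ whenever $z\subset x\otimes y$. For $F\subset\Gamma$, the objects whose constituents have degree in $F$ form a C*-category $\CC_{F}$, which is a subcategory if $F$ is a subgroup.

Let us turn to torsion. A connected semisimple left module C*-category $\M$ over $\CC$ is called a \emph{torsion module} if, for a simple object $m$, only finitely many $x\in\Irr(\CC)$ satisfy $m\subset x\otimes m$. The internal endomorphism object of $m$ is then a connected Q-system $Q\in\CC$, and $\M$ is the category $\CC_{Q}$ of right $Q$-modules. The torsion modules of $\Rep(\G)$ correspond to the equivariant Morita equivalence classes of torsion actions of $\G$ \cite{DY, AdC}. One says that $\G$ is \emph{torsion-free} if $\Rep(\G)$ itself is the only one.

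The categories of bimodules ${}_{Q}\CC_{Q}$ are said to be \emph{Morita equivalent} to $\CC$. This is an equivalence relation, and it induces bijections between torsion modules. The objects of $\CC$, $\M$ and ${}_{Q}\CC_{Q}$ are $1$-morphisms of a rigid C*-$2$-category, in which $Q = m\otimes\overline{m}$ and \eqref{eq:volume} still holds. If $Q\subset u$, then $\overline{m}\otimes u\otimes m$ generates ${}_{Q}\CC_{Q}$ and its $n$-th power is contained in $\overline{m}\otimes u^{2n}\otimes m$. By \eqref{eq:volume}, polynomial growth of order at most $D$ is therefore invariant under Morita equivalence.

We denote by $\ZZ(\CC)$ the algebraic Drinfeld center. Its objects are the $V\in\CC$ equipped with a half-braiding $c_{x} = c^{V}_{x} : x\otimes V\to V\otimes x$. It is an abelian braided pivotal category, in general not semisimple, whose partial traces are computed in $\CC$. The unitary half-braidings form a full semisimple subcategory $\ZZ_{u}(\CC)$. The functor $V\mapsto V\otimes Q$ is a braided equivalence $\ZZ(\CC)\to\ZZ({}_{Q}\CC_{Q})$ which identifies the unitary centers \cite{Sch, NY}. We will also use unitary half-braidings on ind-objects, that is, on formal sums $H = \bigoplus_{a\in\Irr(\CC)}a\otimes H_{a}$ where the $H_{a}$ are Hilbert spaces \cite{NY}. The next definition describes the first cohomology of \cite{PSV} in this language.

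\begin{de}
A \emph{cocycle} with values in $(H, c)$ is a natural family of morphisms $b_{x} : x\to H\otimes x$ such that
\begin{equation}\label{eq:cocycle}
b_{x\otimes y} = b_{x}\otimes 1_{y} + (c_{x}\otimes 1_{y})(1_{x}\otimes b_{y}).
\end{equation}
The \emph{coboundary} of $\xi : \one\to H$ is the cocycle $(\partial\xi)_{x} = c_{x}(1_{x}\otimes\xi) - \xi\otimes 1_{x}$.
\end{de}

Coboundaries are bounded uniformly in $x$. If $b$ is a cocycle with values in $V\in\ZZ_{u}(\CC)$, then the matrices $\left(\begin{smallmatrix} c_{x} & b_{x}\\ 0 & 1\end{smallmatrix}\right)$ form a half-braiding on $V_{b} = V\oplus\one$. We get an extension in $\ZZ(\CC)$
\begin{equation}\label{eq:extension}
0\longrightarrow V\longrightarrow V_{b}\longrightarrow\one\longrightarrow 0,
\end{equation}
which splits if and only if $b$ is a coboundary. Every extension of $\one$ by $V$ has this form.

It remains to state the conjecture. A \emph{$\CC$-algebra} is a separable C*-algebra together with a left action of $\CC$ on its category $\A$ of countably generated Hilbert modules. We simply denote it by $\A$. It is \emph{semisimple} if the C*-algebra is a $c_{0}$-sum of algebras of compact operators, and we view torsion modules as semisimple $\CC$-algebras. We use the following results of \cite{AKK}. The $\CC$-algebras form a category $KK^{\CC}$, triangulated by mapping cones, which is universal for stable, homotopy invariant and split exact functors. It is invariant under Morita equivalence of $\CC$. Finally, sending a $\G$-C*-algebra to its category of equivariant Hilbert modules identifies $KK^{\G}$ with $KK^{\Rep(\G)}$. Under this identification $C(\G)$ corresponds to the fiber functor, hence is semisimple.

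We write $\langle\mathcal{S}\rangle$ for the smallest class of objects containing $\mathcal{S}$ which is closed under KK-equivalences, suspensions, mapping cones, retracts and countable $c_{0}$-sums. Let $\T_{\CC}$ be the class of all $\M\otimes C$, where $\M$ is a torsion module and $C$ is a separable C*-algebra with no action, and put $\T_{\G} = \T_{\Rep(\G)}$. By \cite[Sec 5]{AS}, every $A\in KK^{\G}$ fits into an exact triangle
\begin{equation}\label{eq:triangle}
\widetilde{A}\longrightarrow A\longrightarrow N\longrightarrow\Sigma\widetilde{A}
\end{equation}
with $\widetilde{A}\in\langle\T_{\G}\rangle$ and $KK^{\G}_{\ast}(B, N) = 0$ for all $B\in\T_{\G}$. By Baaj-Skandalis duality, $A$ runs through the reduced crossed products of all $\widehat{\G}$-C*-algebras.

\begin{de}
The quantum group $\widehat{\G}$ satisfies the \emph{Baum-Connes conjecture with coefficients} if the assembly map $K_{\ast}(\widetilde{A})\to K_{\ast}(A)$ is bijective for all $A$. A category $\CC$ has the \emph{strong Baum-Connes property} if $\langle\T_{\CC}\rangle = KK^{\CC}$. For $\CC = \Rep(\G)$, this is the property used in \cite{FM}.
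\end{de}

\section{Structure and torsion}\label{sec:structure}

In this section $\CC$ is a category of polynomial growth of order at most $D$, with generator $u$. We first produce non-trivial cocycles with values in $\ZZ_{u}(\CC)$, and then show that they come either from gradings or from a compact Lie group.

\subsection{Harmonic cocycles}

This subsection adapts N. Ozawa's proof \cite{Oz} of Gromov's theorem, which itself builds on work of Y. Shalom \cite{Sh}. Given a unitary half-braiding on an ind-object $H$, define a contraction $M$ of the Hilbert space $\Hom(\one, H)$ by $M\xi = \tr_{u}(c_{u}(1_{u}\otimes\xi))$. For a cocycle $b$, set
\begin{equation*}
\mu(x) = \tr_{x}(b_{x})\in\Hom(\one, H)\quad\text{and}\quad\Vert b\Vert_{2}^{2} = \tr_{u}(b_{u}^{*}b_{u}).
\end{equation*}
We call $b$ \emph{harmonic} if $\mu(u) = 0$. By \eqref{eq:cocycle} we have $\mu(u\otimes y) = \mu(u) + M\mu(y)$, so in that case $\mu(u^{n}) = 0$ for all $n$. Let us say that $H$ is \emph{of adjoint type} if each of its irreducible constituents is contained in $y\otimes\overline{y}$ for some irreducible $y$.

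\begin{lem}\label{lem:harmonic}
If $\Irr(\CC)$ is infinite, there is a non-zero harmonic cocycle with values in an ind-object of adjoint type.
\end{lem}

\begin{proof}
By \cite[Sec 3 and 4]{NY}, the ind-object $H = \bigoplus_{y\in\Irr(\CC)}y\otimes\overline{y}$ has a unitary half-braiding for which $M$ is multiplication by $u/d(u)$ on $\ell^{2}(\Irr(\CC))$. This is a symmetric irreducible matrix with non-negative entries which fixes the function $d$. If $\xi$ is the restriction of $d$ to $B_{n}$, then $\Vert\xi\Vert^{2} = \vert B_{n}\vert$ and $\langle M\xi, \xi\rangle\geqslant\vert B_{n-1}\vert$, so that $1$ is in the spectrum of $M$. It is not an eigenvalue. Indeed, if $M\xi = \xi$ then $\xi/d$ is a harmonic function of an infinite irreducible Markov chain and vanishes at infinity, hence is zero.

We can therefore find $\epsilon_{k} > 0$ tending to $0$ and unit vectors $\xi_{k}$ in the spectral subspace of $1 - M$ for $[\epsilon_{k}/2, 2\epsilon_{k}]$. Since $\Vert\partial\xi\Vert_{2}^{2} = 2\langle(1 - M)\xi, \xi\rangle$, the cocycles $b^{k} = \epsilon_{k}^{-1/2}\partial\xi_{k}$ satisfy
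\begin{equation*}
1\leqslant\Vert b^{k}\Vert_{2}\leqslant 2\quad\text{and}\quad\Vert\tr_{u}(b^{k}_{u})\Vert\leqslant 2\epsilon_{k}^{1/2}.
\end{equation*}
By \eqref{eq:cocycle}, the sequence $(b^{k}_{x})_{k}$ is bounded for each $x$. Now replace each multiplicity space $H_{a}$ by its ultrapower. This operation is a C*-functor, and it commutes with tensoring by objects of $\CC$ because the fusion matrices have finite rows and columns. We thus get a unitary half-braiding on an ind-object with the same constituents, and $(b^{k})_{k}$ defines the required cocycle.
\end{proof}

We will need the invariance of the Haar weight. For a natural family $\zeta_{y} : a\otimes y\to a'\otimes y$ supported on finitely many irreducible objects, set $\int\zeta_{y} = \sum_{y\in\Irr(\CC)}d(y)\Tr_{y}(\zeta_{y})$. Then
\begin{equation}\label{eq:haar}
\int\zeta_{u\otimes y} = \left(\int\zeta_{y}\right)\otimes 1_{u}.
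\end{equation}
To see this, decompose $u\otimes y$ with isometries $v : z\to u\otimes y$, and let $v' : \overline{u}\otimes z\to y$ correspond to $v$ under Frobenius reciprocity. For fixed $z$ we have $\sum_{y, v}d(y)v'^{*}v' = d(z)1_{\overline{u}\otimes z}$, and \eqref{eq:haar} follows by moving $v'$ around the trace.

\begin{prop}\label{prop:finitedim}
If $\Irr(\CC)$ is infinite, then some object of $\ZZ_{u}(\CC)$ of adjoint type carries an unbounded cocycle.
\end{prop}

\begin{proof}
Let $H$ and $b$ be given by Lemma \ref{lem:harmonic}. The algebra $\End(H) = \prod_{a}B(H_{a})$ has the semifinite trace $\Tr = \sum_{a}d(a)\Tr_{H_{a}}$, whose $L^{2}$-norm dominates the operator norm. Set
\begin{equation*}
\Sigma_{n} = \tr_{u^{n}}(b_{u^{n}}b_{u^{n}}^{*})\in\End(H)\quad\text{and}\quad\Theta(T) = \tr_{u}(c_{u}(1_{u}\otimes T)c_{u}^{*}).
\end{equation*}
The operators $\Sigma_{n}$ are positive of finite rank. When we expand $b_{u\otimes u^{n}}b_{u\otimes u^{n}}^{*}$ with \eqref{eq:cocycle}, the cross terms are killed by $\tr_{u^{n}}$ because $\mu(u^{n}) = 0$. Hence $\Sigma_{n+1} = \Sigma_{1} + \Theta(\Sigma_{n})$.

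On $L^{2}(\End(H))$ we have $\Theta = j_{2}^{*}j_{1}$, where $j_{1}(T) = c_{u}(1_{u}\otimes T)c_{u}^{*}$ and $j_{2}(T) = T\otimes 1_{u}$ are isometries into $L^{2}(\End(H\otimes u), \Tr/d(u))$. So $\Theta$ is a contraction, and its fixed vectors are the $T$ with $j_{1}(T) = j_{2}(T)$, that is, those which commute with the half-braiding. By the mean ergodic theorem, $\Sigma_{n}/n$ converges to the orthogonal projection $\Sigma_{\infty}$ of $\Sigma_{1}$ onto the fixed vectors. We claim that $\Sigma_{\infty}\neq 0$.

Let $f_{n}(y) = \dim\CC(y, u^{n})/(d(u)^{n}d(y))$, seen as a natural endomorphism of the identity functor. It satisfies $\int\zeta_{y}f_{n}(y) = \tr_{u^{n}}(\zeta_{u^{n}})$. By concavity of the logarithm, the entropy $h_{n} = -\sum_{y}d(y)^{2}f_{n}(y)\log f_{n}(y)$ is at most $\log\vert B_{n}\vert = O(\log n)$. Equip $\bigoplus_{y\in\Irr(\CC)}\End(u\otimes y)$ with the trace $\tau = \tr_{u}\circ\int$, and consider its elements
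\begin{equation*}
p = \big(1_{u}\otimes f_{n}(y)\big)_{y}\quad\text{and}\quad q = \big(f_{n+1}(u\otimes y)\big)_{y}.
\end{equation*}
They are positive, they commute, and they have trace $1$ by \eqref{eq:haar}. If $z\subset u\otimes y$, then $d(z)\leqslant d(u)d(y)$ and $z$ occurs in $u^{n+1}$ at least as often as $y$ occurs in $u^{n}$. Thus $p\leqslant d(u)^{2}q$. Moreover $\tau(p\log p) = -h_{n}$ and $\tau(p\log q) = -h_{n+1}$. Since $(t-1)^{2}\leqslant 2d(u)^{2}(t\log t - t + 1)$ on $[0, d(u)^{2}]$, we obtain
\begin{equation}\label{eq:entropy}
\tau\big((p - q)^{2}q^{-1}\big)\leqslant 2d(u)^{2}(h_{n+1} - h_{n}),
\end{equation}
the inverse being taken on the support of $q$. On the other hand, \eqref{eq:cocycle}, \eqref{eq:haar} and harmonicity give
\begin{equation*}
\int b_{u\otimes y}\,p_{y} = b_{u},\qquad\int b_{u\otimes y}\,q_{y} = \mu(u^{n+1})\otimes 1_{u} = 0,\qquad\int b_{u\otimes y}\,q_{y}\,b_{u\otimes y}^{*} = \Sigma_{n+1}\otimes 1_{u}.
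\end{equation*}
Put $g_{y} = (b_{u}^{*}\otimes 1_{y})b_{u\otimes y}$. Then $\tau(g(p - q)) = \Vert b\Vert_{2}^{2}$ and $\tau(gqg^{*})\leqslant\Vert\Sigma_{n+1}\Vert\,\Vert b\Vert_{2}^{2}$. The Cauchy-Schwarz inequality and \eqref{eq:entropy} yield
\begin{equation*}
\Vert b\Vert_{2}^{2}\leqslant 2d(u)^{2}(h_{n+1} - h_{n})\Vert\Sigma_{n+1}\Vert.
\end{equation*}
If $\Sigma_{\infty}$ were zero, then $n(h_{n+1} - h_{n})$ would tend to infinity. This contradicts $h_{n} = O(\log n)$ and proves the claim.

Let $e$ be a non-zero spectral projection of $\Sigma_{\infty}$ for an interval $[\delta, \infty)$ with $\delta > 0$. It has finite trace and commutes with the half-braiding, so its range is an object of $\ZZ_{u}(\CC)$ of adjoint type. The cocycle $b' = (e\otimes 1)b$ satisfies $\tr_{u^{n}}(b'^{*}_{u^{n}}b'_{u^{n}}) = \Tr(e\Sigma_{n}) = n\Tr(e\Sigma_{\infty})$, hence is unbounded.
\end{proof}

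\subsection{Construction of a compact Lie group}

Let us call a simple object of $\ZZ_{u}(\CC)$ \emph{essential} if it carries a cocycle which is not a coboundary. In view of \eqref{eq:extension}, this notion is invariant under Morita equivalence. The key observation is that essential objects braid trivially.

\begin{lem}\label{lem:symmetric}
Let $V_{1}, \dots, V_{r}$ be essential objects. The subcategory of $\ZZ_{u}(\CC)$ which they generate is equivalent, as a braided C*-tensor category, to $\Rep(K)$ for a compact Lie group $K$.
\end{lem}

\begin{proof}
Let $V$ be essential and let $\theta$ be a natural endomorphism of the identity functor of $\ZZ(\CC)$. The scalars $\theta_{V}$ and $\theta_{\one}$ are equal, since otherwise the eigenspaces of $\theta_{V_{b}}$ would split \eqref{eq:extension}. Let us apply this to $\theta_{X} = \Tr_{V'}(c^{X}_{V'}c^{V'}_{X})$ for a fixed $V'\in\ZZ_{u}(\CC)$. We find that the unitary $c^{V}_{V'}c^{V'}_{V}$ has normalized trace $1$, so it is the identity. Applying it to the twist $\theta_{X} = \Tr_{X}(c^{X}_{X})$ shows that $V$ has twist $1$. The subcategory is therefore symmetric with trivial twist, and it is $\Rep(K)$ by the Doplicher-Roberts theorem \cite{DR}. The compact group $K$ acts faithfully on $\bigoplus_{i}V_{i}$, so it is a Lie group.
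\end{proof}

Fix pairwise non-isomorphic essential objects $V_{1}, \dots, V_{r}$. We see each representation $\pi$ of $K$, on a Hilbert space $H_{\pi}$, as an object of $\ZZ_{u}(\CC)$. We will use the \emph{de-equivariantization} $\CT$ of $\CC$, that is, the category of free modules over the commutative algebra of regular functions on $K$ (see \cite{Mu} and \cite[Sec 8.23]{EGNO}). It has the same objects as $\CC$, and $\CT(x, y)$ is the completion of $\bigoplus_{\pi\in\Irr(K)}H_{\pi}^{*}\otimes\CC(x, \pi\otimes y)$. These are the $K$-C*-algebras and bimodules attached by \cite{DY} to the $\Rep(K)$-module $\CC$, and the half-braidings provide their tensor product. Let $\psi(\phi)\in\CT(\pi, \one)$ be the morphism defined by $\phi\in H_{\pi}^{*}$ and $1_{\pi}$. By construction, the following hold.
\begin{enumerate}[(D1)]
\item $\CT$ is a C*-tensor category, whose unit need not be simple. The group $K$ acts on its morphism spaces, compatibly with all the operations, and the fixed points form $\CC$.
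\item $\psi(\phi)$ is linear and equivariant in $\phi$, natural in $\pi$, and $\psi(\phi\otimes\phi') = \psi(\phi)\otimes\psi(\phi')$. An orthonormal basis of $H_{\pi}^{*}$ gives in this way a unitary $\pi\to\one^{\oplus\dim\pi}$. Moreover $(\psi(\phi)\otimes 1_{x})c^{\pi}_{x} = 1_{x}\otimes\psi(\phi)$.
\item The $K$-finite part of $\CT(x, y)$ is spanned by the morphisms $(\psi(\phi)\otimes 1_{y})T$ with $T\in\CC(x, \pi\otimes y)$.
\end{enumerate}
The algebra $\CT(\one, \one)$ is commutative and $K$ acts ergodically on it. It is therefore $C(X)$ with $X = K/L$, for a closed subgroup $L$. In the next two lemmas we make the following assumption:
\begin{equation}\label{eq:assumption}
\text{no category Morita equivalent to $\CC$ is graded by an infinite group.}
\end{equation}

\begin{lem}\label{lem:connected}
After replacing $\CC$ by a Morita equivalent category, $L$ is the identity component $K^{0}$ of $K$ and the spaces $\CT(x, y)$ are finite-dimensional. Moreover, $\CC$ has a grading $x\mapsto g_{x}$ by a group of $K$-equivariant automorphisms of $C(X)$ which is transitive on $X$, and such that $1_{x}\otimes f = g_{x}(f)\otimes 1_{x}$ for $f\in C(X)$.
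\end{lem}

\begin{proof}
By (D2) we have $\CT(\pi, \rho) = C(X)\otimes B(H_{\pi}, H_{\rho})$, hence $\CC(\pi, \rho) = \Hom_{L}(H_{\pi}, H_{\rho})$. The $V_{i}$ thus generate a copy of $\Rep(L)$ in $\CC$, on which the half-braiding of each $\pi$ is the flip. Consider the Q-system $Q = C(L/L^{0})\in\Rep(L)$. The bimodule maps $Q\to\pi\otimes Q$ are the $L^{0}$-fixed vectors of $H_{\pi}$, compatibly with tensor products. Passing to ${}_{Q}\CC_{Q}$ therefore replaces $L$ by $L^{0}$, and we may assume that $L$ is connected.

Let $x\in\Irr(\CC)$. Since $K$ acts ergodically on $\CT(x, x)$, the center of this algebra is $C(X_{x})$ for a homogeneous space $X_{x}$. The embedding $f\mapsto f\otimes 1_{x}$ gives an equivariant surjection $X_{x}\to X$. The conjugate equations for $x$ provide a conditional expectation $\tr_{x}$ onto $C(X)$, with $T\leqslant d(x)^{2}\tr_{x}(T)\otimes 1_{x}$ for $T\geqslant 0$. The fibers of $X_{x}\to X$ consequently have at most $d(x)^{2}$ points. The connected group $L$ is transitive on one of them, so $X_{x} = X$. The same holds for $f\mapsto 1_{x}\otimes f$, and this defines $g_{x}$. Clearly $g_{z} = g_{x}g_{y}$ if $z\subset x\otimes y$, so the $g_{x}$ form a group $\Gamma$, which is finite by \eqref{eq:assumption}.

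Suppose that $\Gamma$ is not transitive on $X$. The $\Gamma$-invariant functions form a $K$-submodule, which then contains all the functions $\psi(\phi)\xi$ for some non-trivial irreducible $\pi$ and some non-zero $\xi\in\CC(\one, \pi)$. By (D2), their invariance means that $c^{\pi}_{x}(1_{x}\otimes\xi) = \xi\otimes 1_{x}$ for all $x$. So $\xi$ is a non-zero morphism $\one\to\pi$ in $\ZZ_{u}(\CC)$, which is absurd. Hence $\Gamma$ is transitive, $X$ is finite and $L = K^{0}$. Finally, for $z$ irreducible, $\CT(\one, z)$ either vanishes or embeds into some $\CT(\one, \pi) = C(X)\otimes H_{\pi}$. By Frobenius reciprocity, all morphism spaces are finite-dimensional.
\end{proof}

We keep this choice of $\CC$, and use the cocycles to show that $K^{0}$ acts on $\CT$ by inner automorphisms. Recall that the automorphism group of a compact semisimple Lie algebra is the semidirect product of its identity component with the finite group of \emph{pinned} automorphisms, namely those which permute a fixed system of Chevalley generators.

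\begin{lem}\label{lem:inner}
There is a simply connected compact Lie group $S$ and a group $\Phi$ of pinned automorphisms of $S$ such that $K = (S/Z(S))\rtimes\Phi$. We have $r\leqslant\dim S$, and no $V_{i}$ has a non-zero $S$-fixed vector. Moreover, there are unitary representations $U_{x} : S\to\CT(x, x)$ such that, for $s\in S$, $\sigma\in\Phi$ and $T\in\CT(x, y)$,
\begin{equation*}
U_{x\otimes y}(s) = U_{x}(s)\otimes U_{y}(s),\qquad s\cdot T = U_{y}(s)TU_{x}(s)^{*},\qquad\sigma\cdot U_{x}(s) = U_{x}(\sigma(s)).
\end{equation*}
\end{lem}

\begin{proof}
Let $V$ be one of the $V_{i}$, and let $b$ be a cocycle which is not a coboundary. Suppose first that $V$ has a non-zero $K^{0}$-fixed vector. Then $K^{0}$ acts trivially by irreducibility, so $V$ is a multiple of $\one$ in $\CC$. For $x$ irreducible, the formula $a_{x}(\xi)\otimes 1_{x} = c_{x}(1_{x}\otimes\xi) + b_{x}$ defines an affine isometry $a_{x}$ of $\CC(\one, V)$. By \eqref{eq:cocycle}, $x\mapsto a_{x}$ is a grading. Its group is finite by \eqref{eq:assumption}, so it fixes a point $\xi$ and $b = -\partial\xi$. This contradiction shows that $V$ has no $K^{0}$-fixed vector.

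For $\pi\in\Rep(K)$, the double braiding on $V_{b}\otimes\pi$ is the matrix $\left(\begin{smallmatrix} 1 & b_{\pi}\\ 0 & 1\end{smallmatrix}\right)$. It is a morphism of $\ZZ(\CC)$, hence so is $b_{\pi} : \pi\to V\otimes\pi$. In other words, $b_{\pi}$ is a $K$-intertwiner. For $\phi\in H_{V}^{*}$, the operators $(\phi\otimes 1)b_{\pi}\in B(H_{\pi})$ are natural in $\pi$, and they satisfy the Leibniz rule by \eqref{eq:cocycle}. By Tannaka duality, they are the action of an element $\kappa(\phi)$ of the complexified Lie algebra $\kk_{\C}$ of $K$. The map $\kappa : H_{V}^{*}\to\kk_{\C}$ is equivariant.

Now set $\beta_{x}(\phi) = (\psi(\phi)\otimes 1_{x})b_{x}\in\CT(x, x)$. This is equivariant in $\phi$ and natural for the morphisms of $\CC$. By \eqref{eq:cocycle} and (D2),
\begin{equation}\label{eq:leibniz}
\beta_{x\otimes y}(\phi) = \beta_{x}(\phi)\otimes 1_{y} + 1_{x}\otimes\beta_{y}(\phi).
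\end{equation}
For $\phi'\in H_{\pi}^{*}$ we have $\psi(\phi')\beta_{\pi}(\phi) = \psi((\phi\otimes\phi')b_{\pi}) = -\kappa(\phi)\cdot\psi(\phi')$. Together with \eqref{eq:leibniz} and (D3), this gives
\begin{equation}\label{eq:commutator}
\beta_{y}(\phi)T - T\beta_{x}(\phi) = \kappa(\phi)\cdot T\quad\text{for all } T\in\CT(x, y).
\end{equation}
The center of $\CT(x, x)$ is finite-dimensional, hence fixed by $K^{0}$. If $\kappa$ were zero, $\beta_{x}$ would be an equivariant map from $H_{V}^{*}$ to this center. It would then vanish, and so would $b$. Therefore $\kappa$ is injective, and its image is an ideal of $\kk_{\C}$ with trivial center.

The ideals obtained from $V_{1}, \dots, V_{r}$ are pairwise inequivalent irreducible representations of $K$, so their sum is direct. It is a faithful representation of $K$. A complementary ideal acts trivially on it, hence is zero. It follows that $\kk$ is semisimple of dimension at least $r$, and that the adjoint representation of $K$ is faithful. This gives the description of $K$, with $S$ the universal cover of $K^{0}$.

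Identifying $\kk_{\C}$ with $\bigoplus_{i}H_{V_{i}}^{*}$, we get equivariant maps $\beta_{x} : \kk_{\C}\to\CT(x, x)$ which satisfy \eqref{eq:leibniz}, and \eqref{eq:commutator} with $\kappa = \id$. Taking $T$ in the range of $\beta_{x}$ in \eqref{eq:commutator} shows that $\beta_{x}$ is a Lie algebra homomorphism. For $A\in\kk$, the element $\beta_{x}(A) + \beta_{x}(A)^{*}$ is central because $K$ preserves adjoints. It is equivariant in $A$, hence zero. We can now integrate $\beta_{x}$ to the representation $U_{x}$.
\end{proof}

The representations $U_{x}$ will allow us to split off the group $S$. Here is the resulting model.

\begin{de}\label{de:model}
Let $\Phi$ be a finite group acting on a compact Lie group $R$, and let $\F$ be a category graded by $\Phi$. The objects of $\F[R]$ are the pairs $(x, U)$ where $x\in\F$ and $U : R\to\F(x, x)$ is a unitary representation. Its morphisms are the morphisms of $\F$ which intertwine the representations. For $x$ of degree $\sigma$, the tensor product is
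\begin{equation*}
(x, U)\otimes(y, U') = \big(x\otimes y,\ s\mapsto U(s)\otimes U'(\sigma^{-1}(s))\big).
\end{equation*}
\end{de}

The category $\F[R]$ contains both $\Rep(R)$ and $\F$. Its irreducible objects are the products $\pi\otimes f$ of an irreducible object of each, and $f\otimes\pi\cong(\pi\circ\sigma^{-1})\otimes f$ if $f$ has degree $\sigma$. We can now prove the main result of this subsection.

\begin{thm}\label{thm:dichotomy}
Let $\CC$ be a category of polynomial growth. Then $\CC$ is Morita equivalent to a category $\CC'$ for which one of the following holds.
\begin{enumerate}[(i)]
\item $\CC'$ is graded by an infinite group.
\item There are a simply connected compact Lie group $S$, possibly trivial, a group $\Phi$ of pinned automorphisms of $S$ and a fusion category $\F$ graded by $\Phi$, such that $\Rep(S/Z(S))\subset\CC'\subset\F[S]$.
\end{enumerate}
\end{thm}

\begin{proof}
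We may assume \eqref{eq:assumption}. Given $r$ distinct essential objects, we have just seen that a category Morita equivalent to $\CC$ contains $\Rep(K^{0})$ with $\dim K\geqslant r$. This forces $r\leqslant D$. We can thus take for $V_{1}, \dots, V_{r}$ the list of \emph{all} essential objects, and replace $\CC$ as in Lemma \ref{lem:connected}.

Let $\F$ be the completion under subobjects of the fixed point category $\CT^{\Phi}$. Its unit is simple because $\Phi$ acts simply transitively on $X$. Let $p_{\sigma} = \sigma\cdot p_{e}$ be the minimal projections of $C(X)$. By Lemma \ref{lem:connected}, each $x\in\Irr(\CC)$ has a degree $\tau\in\Phi$ such that $p_{\sigma}\otimes 1_{x} = 1_{x}\otimes p_{\sigma\tau}$ for all $\sigma$, and all degrees occur. There is no non-zero morphism of $\CT$ between objects of different degrees, so $\F$ is graded by $\Phi$. Set
\begin{equation*}
U'_{x}(s) = \sum_{\sigma\in\Phi}p_{\sigma}\otimes U_{x}(\sigma(s)).
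\end{equation*}
This is a unitary representation of $S$, and it is fixed by $\Phi$. For $x$ of degree $\tau$ we have $U'_{x\otimes y}(s) = U'_{x}(s)\otimes U'_{y}(\tau^{-1}(s))$. Hence $x\mapsto(x, U'_{x})$ is a unitary tensor functor $\CC\to\F[S]$. A morphism of $\CT^{\Phi}$ intertwines the representations $U'$ if and only if it intertwines the representations $U$. By Lemma \ref{lem:inner}, this means that it is fixed by $K$, so the functor is fully faithful. For $\pi\in\Rep(K)$, the $\Phi$-invariant morphisms $\sum_{\sigma}p_{\sigma}\psi(\sigma\phi)$ identify the image of $\pi$ with its pullback in $\Rep(S)\subset\F[S]$. We thus have $\Rep(S/Z(S))\subset\CC\subset\F[S]$.

It remains to see that $\F$ is a fusion category. It is generated by $u$, and for every irreducible $f\subset u^{n}$ of $\F$ there is $\pi$ such that $\pi\otimes f\in B_{n}$. So $\F$ has polynomial growth. Moreover $f\otimes\overline{f}$ has trivial degree, so it is contained in $\pi\otimes f\otimes\overline{f}\otimes\overline{\pi}$ and belongs to $\CC$. Suppose that $\Irr(\F)$ is infinite. Proposition \ref{prop:finitedim} gives $V\in\ZZ_{u}(\F)$ of adjoint type with an unbounded cocycle. By what precedes, $V$ with the trivial representation of $S$ is an object of $\CC$ of trivial degree. By naturality, its half-braiding and its cocycle consist of morphisms of $\F[S]$. Restricting them to $\CC$, we obtain an object of $\ZZ_{u}(\CC)$ with an unbounded cocycle. One of its simple summands is essential, hence is some $V_{i}$. But $S$ acts trivially on it, contradicting Lemma \ref{lem:inner}.
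\end{proof}

\subsection{Infinite gradings}

In case (i) of Theorem \ref{thm:dichotomy}, we will argue by induction on the order of growth. The finite generation needed for this is obtained by an argument going back to J. Milnor \cite{Mi}.

\begin{lem}\label{lem:kernel}
Assume that $\CC$ is graded by an infinite group $\Gamma$. Then $\Gamma$ is finitely generated and virtually nilpotent. For each finite subgroup $F\subset\Gamma$, the category $\CC_{F}$ has polynomial growth of order at most $D - 1$.
\end{lem}

\begin{proof}
The degrees of the elements of $B_{n}$ form a ball of radius $n$ in $\Gamma$, so the first assertion is Gromov's theorem \cite{Gr}. In particular, $\Gamma$ has a subgroup $\Gamma'$ of finite index which is an iterated extension of copies of $\Z$. Choose irreducible objects $t_{0} = \one, t_{1}, \dots, t_{k}$ whose degrees represent $\Gamma'\backslash\Gamma$. Since $\one\subset\overline{t}_{i}\otimes t_{i}$, the category $\CC_{\Gamma'}$ is generated by those objects $t_{i}\otimes s\otimes\overline{t}_{j}$, with $s\in B_{1}$, whose degree lies in $\Gamma'$. A finitely generated subcategory of $\CC$ has polynomial growth. To prove that $\CC_{e}$ is finitely generated, it is therefore enough to treat the case $\Gamma = \Z$.

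In that case, let $t$ be irreducible of degree $1$ and write $t^{-k} = \overline{t}^{\otimes k}$. Let $w_{0}$ be the sum of the objects $s\otimes t^{-\deg s}$ for $s\in B_{1}$ and of their conjugates. Set
\begin{equation*}
w_{k+1} = w_{k}\oplus(t\otimes w_{k}\otimes\overline{t})\oplus(\overline{t}\otimes w_{k}\otimes t),
\end{equation*}
and let $\DD_{k}$ be generated by $w_{k}$. Any product of elements of $B_{1}$ of total degree $0$ is contained in a product of objects $t^{k}\otimes w_{0}\otimes t^{-k}$, so $\CC_{0} = \bigcup_{k}\DD_{k}$. Moreover, $\DD_{k+1}$ is generated by $\DD_{k}$, $t\otimes\DD_{k}\otimes\overline{t}$ and $\overline{t}\otimes\DD_{k}\otimes t$. If two consecutive terms agree, the sequence is thus stationary and we are done. Otherwise, choose for each $k\geqslant 1$ an irreducible $x_{k}\subset w_{k}$ outside $\DD_{k-1}$. Put $E_{0} = \{\one\}$ and $E_{k} = E_{k-1}\cup E_{k-1}\cdot x_{k}$. This union is disjoint by Frobenius reciprocity, so $\vert E_{k}\vert\geqslant 2^{k}$ by \eqref{eq:volume}. But $E_{k}\subset B_{ck^{2}}$ for some constant $c$, contradicting polynomial growth.

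We return to a general $\Gamma$. The category $\CC_{F}$ is generated by $\CC_{e}$ and one irreducible object of each degree, so it is finitely generated. Let $t\in B_{c}$ have a degree of infinite order, and set $E = B_{n}\cap\CC_{F}$. The sets $E\cdot t^{k}$ for $1\leqslant k\leqslant n$ are disjoint subsets of $B_{(c+1)n}$. By \eqref{eq:volume}, $n\vert E\vert = O(n^{D})$.
\end{proof}

\subsection{Application to torsion actions}

We can already draw a conclusion on the generators which appear in the Baum-Connes conjecture.

\begin{thm}\label{thm:torsion}
A category of polynomial growth has only finitely many torsion modules up to equivalence. In particular, if $\widehat{\G}$ has polynomial growth, then $\G$ has only finitely many torsion actions up to equivariant Morita equivalence.
\end{thm}

\begin{proof}
We use induction on the integer $D$, and we may assume that $\CC$ itself satisfies (i) or (ii) in Theorem \ref{thm:dichotomy}. Case (i) does not occur for $D = 0$. Let $\M$ be a torsion module.

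In case (i), attach to each simple $m\in\M$ the set $F_{m} = \{\deg x\mid m\subset x\otimes m\}$. It is a finite subgroup of $\Gamma$, and $F_{m'} = gF_{m}g^{-1}$ if $m'\subset x\otimes m$ with $\deg x = g$. A finitely generated virtually nilpotent group has finitely many conjugacy classes of finite subgroups, so we can choose $m$ with $F_{m}$ in a fixed finite list. The Q-system of $m$ lies in $\CC_{F_{m}}$. By Lemma \ref{lem:kernel} and the induction hypothesis, it belongs to one of finitely many Morita classes.

In case (ii), set $\DD = \Rep(S/Z(S))$. The torsion actions of the connected group $S/Z(S)$ are the algebras $B(H_{\pi})$ with $\pi\in\Irr(S)$, and the Morita class of such an algebra only depends on the central character of $\pi$. Hence there is a constant $c$, independent of $\M$, and a simple $m\in\M$ whose internal endomorphism object $Q'$ over $\DD$ satisfies $d(Q')\leqslant c$. Note that $Q'$ is the largest subobject of $Q = m\otimes\overline{m}$ which lies in $\DD$. Put $E = B_{n}\cap\DD$, and decompose $\sum_{x\in E}d(x)\,x\otimes m = \sum_{z}a_{z}z$ into simple objects. Then $\sum_{z}a_{z}d(z) = \vert E\vert d(m)$, while
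\begin{equation*}
\sum_{z}a_{z}^{2} = \sum_{x, y\in E}d(x)d(y)\dim\DD(x\otimes Q', y)\leqslant c\vert E\vert.
\end{equation*}
For large $n$ we have $\vert E\cdot m\vert\leqslant\vert E\cdot Q\vert\leqslant\vert B_{2n}\vert$. The Cauchy-Schwarz inequality then gives $d(Q) = d(m)^{2}\leqslant c\vert B_{2n}\vert/\vert E\vert$. Both volumes are comparable to $n^{\dim S}$, so $d(Q)$ is bounded independently of $\M$. Since $S$ is semisimple, $\F[S]$ has only finitely many objects below a given dimension. Each of them carries only finitely many connected Q-system structures up to isomorphism by \cite{IK}, and the result follows.
\end{proof}

\section{The Baum-Connes conjecture}\label{sec:bc}

We now run the same induction in KK-theory. All the constructions on algebras used below are functorial and respect Morita equivalences, homotopies, split extensions, mapping cones and $c_{0}$-sums. By the universal property of KK-theory (see \cite{AKK}, and \cite{MN1} for groups), they induce triangulated functors, which send $\langle\mathcal{S}\rangle$ into the class generated by the image of $\mathcal{S}$.

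\subsection{Permanence properties}

Let $\M$ be a $\CC'$-$\CC$-bimodule C*-category which is a countable sum of torsion modules on the right, say $\M = \bigoplus_{i}{}_{Q_{i}}\CC$. For a $\CC$-algebra $\A$, set
\begin{equation*}
\M\boxtimes_{\CC}\A = \bigoplus_{i}{}_{Q_{i}}\A,
\end{equation*}
where ${}_{Q}\A$ is the category of $Q$-modules in $\A$. An object of $\CC'$ acts on $\M$ through a matrix of $Q_{i}$-$Q_{j}$-bimodules in $\CC$ with finite rows and columns. The same matrices turn $\M\boxtimes_{\CC}\A$ into a $\CC'$-algebra, which is semisimple if $\A$ is. Morita equivalences are implemented in this way. For a subcategory $\DD\subset\CC$, we also get an induction functor $\Ind_{\DD}^{\CC} = \CC\boxtimes_{\DD}(\cdot)$, besides the restriction $\Res_{\DD}$.

\begin{de}
A $\CC$-algebra is \emph{compactly induced} if it is of the form $\M\boxtimes_{\F}\B$, where $\F$ is a fusion category, $\B$ is an $\F$-algebra, and $\M$ is a $\CC$-$\F$-bimodule which is a countable sum of torsion modules over $\CC$. We denote this class by $\CI_{\CC}$. We say that $\CC$ has \emph{property (B)} if $\langle\CI_{\CC}\rangle = KK^{\CC}$ and if, moreover, every semisimple $\CC$-algebra lies in the class generated by the torsion modules.
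\end{de}

Taking $\F$ trivial gives back the objects of $\T_{\CC}$. For a classical discrete group, $\CI_{\CC}$ contains the algebras induced from finite subgroups, which are the generators used in \cite{MN1}. The argument for subcategories in the next lemma is that of \cite{Vo2, FM}.

\begin{lem}\label{lem:permanence}
Property (B) and the strong Baum-Connes property are invariant under Morita equivalence and pass to subcategories.
\end{lem}

\begin{proof}
A Morita equivalence preserves torsion modules, and induction sends $\DD_{Q}$ to $\CC_{Q}$. The restriction of a torsion module is a countable sum of torsion modules, directly from the definition. These three operations act on $\M\boxtimes_{\F}\B$ and on $\M\otimes C$ through $\M$. They therefore preserve the classes generated by $\CI$, by $\T$ and by the torsion modules, and they also preserve semisimplicity. This proves the invariance. If $\DD\subset\CC$, then $\DD$ is a direct summand of the $\DD$-bimodule $\CC$. Any $\DD$-algebra $\A$ is thus a direct summand of $\Res_{\DD}\Ind_{\DD}^{\CC}\A$, which proves the second assertion.
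\end{proof}

\begin{lem}\label{lem:graded}
Let $\CC$ be graded by an amenable group $\Gamma$. Let $\mathcal{E}$ be a set of finite subgroups of $\Gamma$ which meets every conjugacy class of finite subgroups. Then every $\CC$-algebra $\A$ belongs to
\begin{equation*}
\big\langle\Ind_{\CC_{F}}^{\CC}\Res_{\CC_{F}}\A\ \big\vert\ F\in\mathcal{E}\big\rangle.
\end{equation*}
In particular, $\CC$ has property (B) if all the $\CC_{F}$ have it.
\end{lem}

\begin{proof}
We first check that $\C\in\langle c_{0}(\Gamma/F)\mid F\in\mathcal{E}\rangle$ in $KK^{\Gamma}$. By \cite{MN1, Me}, there is a morphism to $\C$ from an object of this class, whose cone $N$ satisfies $KK^{\Gamma}_{\ast}(c_{0}(\Gamma/F), N) = K^{F}_{\ast}(N) = 0$ for all finite $F$. The restriction of $N$ to a finite subgroup $F$ lies in the class generated by the algebras $C(F/F')$, and it receives no non-zero morphism from them. It is thus zero in $KK^{F}$. By the Higson-Kasparov theorem \cite{HK}, in the form of \cite[Thm 8.5]{MN1}, it follows that $N = 0$.

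For a $\Gamma$-C*-algebra $C$, let $C\otimes\A$ be the $\CC$-algebra on which an object $x$ of degree $g$ acts by $g$ on the first factor and by $x$ on the second. This defines a functor $KK^{\Gamma}\to KK^{\CC}$, so that $\A\in\langle c_{0}(\Gamma/F)\otimes\A\mid F\in\mathcal{E}\rangle$. Now $\CC$ is the sum of the right $\CC_{F}$-modules $\CC_{gF}$. If $x\in\CC_{gF}$ is irreducible and $Q = \overline{x}\otimes x$, then tensoring by $\overline{x}$ identifies $\CC_{gF}$ with ${}_{Q}(\CC_{F})$, and $\A$ with ${}_{Q}\A$. The action of $\CC$ therefore induces equivalences $\CC_{gF}\boxtimes_{\CC_{F}}\A\to\A$. Their sum identifies $\Ind_{\CC_{F}}^{\CC}\Res_{\CC_{F}}\A$ with $c_{0}(\Gamma/F)\otimes\A$.
\end{proof}

\subsection{Flag manifolds}

Let $S$ be a simply connected compact Lie group and let $\Phi$ be a group of pinned automorphisms. Denote by $T$ the maximal torus of the pinning, by $P$ its weight lattice and by $W$ the Weyl group. Let $\alpha_{i}$ and $\varpi_{i}$ be the simple roots and the fundamental weights. The group $G = S\rtimes\Phi$ acts on the finite set $W$ through $\Phi$. It also acts holomorphically on the flag manifold $Y = S/T = G/G_{T}$, where $G_{T} = T\rtimes\Phi$. When $\Phi$ is trivial, the next result is well known and underlies \cite{MN2}. It is analogous to I. Panin's computation \cite{Pa} of the algebraic K-theory of twisted flag varieties.

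\begin{prop}\label{prop:flag}
The algebras $C(Y)$ and $C(W)$ are isomorphic in $KK^{G}$.
\end{prop}

\begin{proof}
For $\lambda\in P$, let $L_{\lambda} = S\times_{T}\C_{\lambda}$ and let $\chi(\lambda)\in R(S)$ be its holomorphic Euler characteristic. The complex structure is chosen so that, for dominant $\lambda$, this is the irreducible representation of highest weight $\lambda$. Consider the weights
\begin{equation*}
\lambda_{w} = w^{-1}\Big(\sum_{w^{-1}\alpha_{i} < 0}\varpi_{i}\Big),\qquad w\in W.
\end{equation*}
They give a basis of $R(T)$ over $R(S)$ by \cite{St}, and the pairing defined by $\chi$ is perfect by \cite[Prop 1.6]{KL}. In other words,
\begin{equation}\label{eq:gram}
\text{the matrix }\big(\chi(\lambda_{w} + \lambda_{w'})\big)_{w, w'\in W}\text{ is invertible over } R(S).
\end{equation}
Since $\sigma(\lambda_{w}) = \lambda_{\sigma(w)}$ for $\sigma\in\Phi$, the $L_{\lambda_{w}}$ form a $G$-equivariant line bundle over $W\times Y$. Its sections define $a\in KK^{G}(C(W), C(Y))$, and the Dolbeault operators twisted by it define $a'\in KK^{G}(C(Y), C(W))$. The composition $\gamma = a'\circ a$ belongs to the convolution ring $K^{0}_{G}(W\times W)$. Its fiber at $(w, w')$ is the Euler characteristic of $L_{\lambda_{w} + \lambda_{w'}}$, as a virtual representation of the stabilizer of $(w, w')$. We first prove that $\gamma$ is invertible.

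For $\sigma\in\Phi$, let $R_{\sigma}$ be the ring of functions on $T$ of the form $t\mapsto\eta(t\sigma)$, with $\eta$ a virtual character of $S\rtimes\langle\sigma\rangle$. Taking the trace of $t\sigma$ on the fibers over $W^{\sigma}\times W^{\sigma}$ gives a ring homomorphism
\begin{equation*}
\ch_{\sigma} : K^{0}_{G}(W\times W)\longrightarrow M_{W^{\sigma}}(R_{\sigma}).
\end{equation*}
Every element of $S\sigma$ is conjugate under $S$ to an element of $T\sigma$, so the $\ch_{\sigma}$ are jointly injective. Their targets are finitely generated $R(G)$-modules by \cite{Se}. If all the $\ch_{\sigma}(\gamma)$ are invertible, the inverse of $\gamma$ in the product of these targets is integral over $R(G)$. It is then a polynomial in $\gamma$, hence lies in $K^{0}_{G}(W\times W)$. It is thus enough to invert each $\ch_{\sigma}(\gamma)$.

For this we use Jantzen's twining character formula \cite{Ja, FSS}. There is a simply connected compact group $S_{\sigma}$ with weight lattice $P^{\sigma}$ and Weyl group $W^{\sigma}$. Its fundamental weights are the sums of the $\varpi_{i}$ over the $\sigma$-orbits, and its simple roots are positive multiples of the corresponding sums of the $\alpha_{i}$. Let $\lambda\in P^{\sigma}$ be dominant, and let $\sigma$ act on the irreducible $S$-module of highest weight $\lambda$ by fixing the highest weight vector. The formula says that the trace of $t\sigma$ on this module is the irreducible character of $S_{\sigma}$ of highest weight $\lambda$, evaluated at $t$.

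Now let $\lambda\in P^{\sigma}$ be arbitrary, and let $\ell(\lambda)\in R_{\sigma}$ be the Lefschetz number of $t\sigma$ on $L_{\lambda}$. For generic $t$, the fixed points of $t\sigma$ on $Y$ are the elements of $W^{\sigma}$, and they are non-degenerate. These elements have $\sigma$-fixed representatives in $S$, namely their Tits lifts. The Atiyah-Bott formula \cite{AB} thus gives $\ell(\lambda) = \sum_{v\in W^{\sigma}}k_{v}e^{v\lambda}$, for rational functions $k_{v}$ on $T$ which do not depend on $\lambda$. Weyl's formula for the Euler characteristic $\chi_{S_{\sigma}}(\lambda)$ of the group $S_{\sigma}$ has the same form, and the two agree for dominant $\lambda$. The characters $\lambda\mapsto e^{v\lambda}$ of the dominant cone are linearly independent, so $\ell = \chi_{S_{\sigma}}$ on all of $P^{\sigma}$. Finally, for $w\in W^{\sigma}$ the set of $i$ with $w^{-1}\alpha_{i} < 0$ is $\sigma$-invariant, so that $\lambda_{w}$ is also the weight attached to $w$ for the group $S_{\sigma}$. Hence $\ch_{\sigma}(\gamma)$ is the matrix \eqref{eq:gram} of $S_{\sigma}$, which is invertible over $R(S_{\sigma})\subset R_{\sigma}$.

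We have shown that $C(Y)\cong C(W)\oplus N$ in $KK^{G}$ for some $N$. Let us restrict to $G_{T}$. The union of the Bruhat cells of complex dimension $k$ is a $G_{T}$-equivariant complex vector bundle over the set $W_{k}$ of elements of length $k$. By the Thom isomorphism, $C(Y)$ is an iterated extension of the $C(W_{k})$ in $KK^{G_{T}}$. These extensions split because $K^{1}_{G_{T}}$ vanishes on finite sets. Thus $C(W)\cong C(W)\oplus N$ in $KK^{G_{T}}$. The endomorphisms of $C(W)$ form a Noetherian $R(G_{T})$-module, which cannot be isomorphic to a proper direct summand of itself. So $N = 0$ in $KK^{G_{T}}$, and inducing back gives $C(Y)\otimes N = 0$ in $KK^{G}$. The identity of $W$ is fixed by $\Phi$, so $\C$ is a retract of $C(W)$, hence of $C(Y)$. We conclude that $N = 0$.
\end{proof}

This is enough to handle the second case of Theorem \ref{thm:dichotomy}. As in \cite{MN2}, the idea is to restrict to the maximal torus.

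\begin{prop}\label{prop:model}
If $\F$ is a fusion category graded by $\Phi$, then $\F[S]$ has property (B).
\end{prop}

\begin{proof}
Let $R$ be either $S$ or $T$. A $\Rep(R)$-algebra is the category of equivariant Hilbert modules over an $R$-C*-algebra $A$, and its module functors are the equivariant correspondences \cite{AKK}. In view of the commutation rule following Definition \ref{de:model}, an $\F[R]$-algebra is therefore an $R$-C*-algebra $A$ with an action of $\F$ by equivariant correspondences, where for an object of degree $\sigma$ the action of $R$ is twisted by $\sigma$ on one side. In this picture, $I_{R}\B = \Ind_{\F}^{\F[R]}\B$ is the $\F$-algebra $\B$ with the trivial action of $R$.

Let $\A$ be an $\F[S]$-algebra. Restricting the action of $S$ gives an $\F[T]$-algebra $\A\vert_{T}$. For a $G$-C*-algebra $C$, we can also form the $\F[S]$-algebra $C\otimes\A$, where $S$ acts diagonally and $\F$ acts on $C$ through its grading. Finally, let $\iota^{*}$ be the pullback along the tensor functor $\iota : \F[S]\to\F[T]$, which is the identity on $\F$. It corresponds to induction from $T$ to $S$. By Proposition \ref{prop:flag},
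\begin{equation}\label{eq:indres}
\iota^{*}(\A\vert_{T})\cong C(Y)\otimes\A\cong C(W)\otimes\A\quad\text{in } KK^{\F[S]}.
\end{equation}
In particular, $\Res_{\F}(\A\vert_{T})\cong\Res_{\F}(C(W)\otimes\A)$ in $KK^{\F}$.

The category $\F[T]$ is graded by the amenable group $P\rtimes\Phi$, and the subgroup $\Phi$ corresponds to $\F$. Since $\Phi$ permutes a basis of $P$, we have $H^{1}(\Psi, P) = 0$ for every subgroup $\Psi\subset\Phi$. Each finite subgroup of $P\rtimes\Phi$ is thus conjugate to such a $\Psi$. By Lemma \ref{lem:graded} and induction in stages, $\A\vert_{T}$ lies in the class generated by the algebras $I_{T}\B_{\Psi}$, where
\begin{equation*}
\B_{\Psi} = \Ind_{\F_{\Psi}}^{\F}\Res_{\F_{\Psi}}(C(W)\otimes\A).
\end{equation*}
We have $I_{T}\B_{\Psi} = (I_{S}\B_{\Psi})\vert_{T}$, so \eqref{eq:indres} applied to $I_{S}\B_{\Psi}$ gives $\iota^{*}(I_{T}\B_{\Psi})\cong I_{S}(C(W)\otimes\B_{\Psi})$. By \eqref{eq:indres} again, $\A$ is a retract of $\iota^{*}(\A\vert_{T})$. Therefore
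\begin{equation*}
\A\in\big\langle I_{S}(C(W)\otimes\B_{\Psi})\ \big\vert\ \Psi\subset\Phi\big\rangle.
\end{equation*}
These generators are compactly induced. If $\A$ is semisimple, then so are the $\F$-algebras $C(W)\otimes\B_{\Psi}$. Since $\F$ is a fusion category, they are sums of torsion modules, and so are their images under $I_{S}$.
\end{proof}

\subsection{Proof of the conjecture}

All the ingredients of the induction are now in place.

\begin{thm}\label{thm:B}
Every category of polynomial growth has property (B).
\end{thm}

\begin{proof}
We use induction on an integer $D$ bounding the order of growth. By Lemma \ref{lem:permanence}, we may assume that the category satisfies (i) or (ii) in Theorem \ref{thm:dichotomy}. In case (ii), which is the only one when $D = 0$, we apply Proposition \ref{prop:model} and Lemma \ref{lem:permanence}. In case (i), Lemma \ref{lem:kernel} shows that the grading group is amenable and that the induction hypothesis applies to each $\CC_{F}$ with $F$ finite. We conclude by Lemma \ref{lem:graded}.
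\end{proof}

Let us translate this back to quantum groups.

\begin{thm}\label{thm:main}
Let $\G$ be a compact quantum group whose dual has polynomial growth.
\begin{enumerate}
\item The algebra $C(\G)$ lies in the localizing subcategory of $KK^{\G}$ generated by the torsion actions.
\item $\widehat{\G}$ satisfies the Baum-Connes conjecture with coefficients.
\item If $\G$ is torsion-free, then it has the strong Baum-Connes property.
\end{enumerate}
\end{thm}

\begin{proof}
The first point follows from Theorem \ref{thm:B} because $C(\G)$ is semisimple. It holds for both left and right actions, since the opposite quantum group has the same growth.

For the second point, we must show that the object $N$ of \eqref{eq:triangle} has trivial K-theory. We use the two-sided crossed product $N\rtimes\G\ltimes B$ of \cite[Sec 3]{AS}, defined for algebras $B$ with an action on the other side. It is a triangulated functor of $B$ with values in $KK$, and it commutes with $c_{0}$-sums. By the adjunction of \cite[Sec 4]{AS}, the orthogonality of $N$ to $\T_{\G}$ means that this functor vanishes on torsion actions. By the first point, it vanishes on $B = C(\G)$. Now $\G\ltimes C(\G)$ is the algebra of compact operators on $L^{2}(\G)$, in which the projection of the trivial representation has rank one. So $N\rtimes\G\ltimes C(\G)$ is Morita equivalent to its corner by that projection. This corner is the cotensor product of $N$ and $C(\G)$, which is $N$, all completions being the same by coamenability. Hence $K_{\ast}(N) = 0$.

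For the third point, set $\CC = \Rep(\G)$. By Theorem \ref{thm:B}, it is enough to show that each compactly induced algebra $\M\boxtimes_{\F}\B$ is in $\T_{\CC}$. By torsion-freeness $\M = \CC^{\oplus I}$, so each $f\in\F$ acts on the right by a matrix $(f_{ij})_{i, j\in I}$ of objects of $\CC$. Let $E_{ij}$ be the finite set of irreducible objects which occur in some $f_{ij}$. Then $E_{ji} = \overline{E}_{ij}$, and the constituents of $E_{ij}\otimes E_{jk}$ lie in $E_{ik}$. In particular, $E_{ii}$ spans a fusion subcategory. Its coefficients form a torsion action of $\G$ which has a character, and which is Morita equivalent to $\C$. This forces $E_{ii} = \{\one\}$. Each $E_{ij}$ is then empty or consists of one invertible object, and being non-empty is an equivalence relation on $I$. Choose a base point $o$ in each class, and reparametrize the $i$-th copy of $\CC$ by the element of $E_{oi}$. All the $f_{ij}$ become multiples of $\one$. This means that $\M = \CC\boxtimes\M_{0}$ for a semisimple right $\F$-module $\M_{0}$. Hence $\M\boxtimes_{\F}\B = \CC\otimes C$, where $C$ is the C*-algebra of $\M_{0}\boxtimes_{\F}\B$.
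\end{proof}

Here are some consequences which do not mention equivariant KK-theory, and one for free wreath products. The passage from the Baum-Connes conjecture to quasidiagonality follows \cite{AS}.

\begin{cor}
Let $\G$ be a compact quantum group whose dual has polynomial growth. Then $C(\G)$ satisfies the UCT and is quasidiagonal. If $\G$ is torsion-free, then $C(\G)$ has no projection other than $0$ and $1$, and $\G\wr_{\ast}S_{N}^{+}$ has the strong Baum-Connes property for all $N\geqslant 4$.
\end{cor}

\begin{proof}
Forgetting the action in Theorem \ref{thm:main} (1) shows that $C(\G)$ is in the bootstrap class. Since $\G$ is coamenable and of Kac type, $C(\G)$ is nuclear and its Haar state $h$ is a faithful trace. It is therefore quasidiagonal by \cite{TWW}.

Assume that $\G$ is torsion-free. Let $h_{\ast}$ be the functional induced by $h$ on $K_{0}(C(\G))$, extended by zero on $K_{1}$. For an action $(A, \alpha)$, the K\"unneth formula allows us to define an endomorphism $\theta_{A} = (\id\otimes h_{\ast})\alpha_{\ast}$ of $K_{\ast}(A)\otimes\R$. It is natural in $A$, and it is idempotent because $(h\otimes h)\Delta = h$. The image of $1 - \theta$ is thus a homological functor which commutes with sums. It vanishes on $\C$, hence on $C(\G)$ by Theorem \ref{thm:main} (1). Composing $\theta_{C(\G)} = \id$ with the counit $\varepsilon$ gives $h_{\ast} = \varepsilon_{\ast}$. So the faithful state $h$ takes integer values on projections, which are therefore trivial. The last assertion follows from Theorem \ref{thm:main} (3) and the theorem of \cite{FM} recalled in the introduction.
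\end{proof}

\subsection{Finite cyclic groups}

One could hope to remove the torsion-freeness assumption from Theorem \ref{thm:main} (3). We end by showing that this is impossible, so that $\CI_{\CC}$ cannot be replaced by $\T_{\CC}$ in Theorem \ref{thm:B}. The obstruction is an equivariant version of the one found by G. Skandalis \cite{Sk} for K-nuclearity.

\begin{prop}\label{prop:counterexample}
Let $p$ be a prime number. If a category Morita equivalent to $\CC$ contains $\Rep(\Z/p\Z)$, then $\CC$ does not have the strong Baum-Connes property.
\end{prop}

\begin{proof}
By Lemma \ref{lem:permanence}, it is enough to treat the compact group $G = \Z/p\Z$. Let $\omega$ be a non-trivial character of $G$. For a $G$-C*-algebra $A$ on which the generator acts by $\alpha$, set
\begin{equation*}
r_{A} = (1 - [\alpha])(1 - \omega)\in KK^{G}(A, A).
\end{equation*}
This is a natural transformation. The torsion actions of $G$ are $\C$, where $\alpha$ is trivial, and $C(G)$, where $\omega$ acts trivially. So $r$ vanishes on $\T_{G}$. If $\mathcal{H}$ is a homological functor which commutes with sums, then so is its localization $\mathcal{H}[r^{-1}]$, and the latter vanishes on $\langle\T_{G}\rangle$. It is therefore enough to find an element of some $\mathcal{H}(A)$ which is not killed by any power of $r$.

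Let $\Lambda$ be a torsion-free cocompact lattice in $Sp(2, 1)$ with a character $\vartheta$ of order $p$. A deep enough congruence subgroup at $p$ of an arithmetic cocompact lattice will do. The group $\Lambda$ has property (T) and infinite conjugacy classes. Let $G$ act on $\ell^{2}(\Lambda)$ through multiplication by $\vartheta$. It then acts on the C*-algebras $A_{0}$ and $B$ generated by the left and right regular representations $\lambda$ and $\rho$. Put
\begin{equation*}
J(A) = \ker(A\otimes_{\max}B\to A\otimes_{\min}B)\quad\text{and}\quad\mathcal{H}(A) = K^{G}_{\ast}(J(A)).
\end{equation*}
The functor $J$ respects stabilizations, homotopies, split extensions, mapping cones and sums, so $\mathcal{H}$ is a functor as above. By \cite{Sk}, the representation of $A_{0}\otimes_{\max}B$ on $\ell^{2}(\Lambda)$ sends $J(A_{0})$ to compact operators. It thus induces an $R(G)$-linear map $\varphi : \mathcal{H}_{0}(A_{0})\to R(G)$.

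Let $e$ be the image of the Kazhdan projection of $\Lambda$ under $s\mapsto\lambda_{s}\otimes\rho_{s}$. It is $G$-invariant, and it lies in $J(A_{0})$ because $\Lambda$ is infinite. On $\ell^{2}(\Lambda)$, the element $(\alpha^{k}\otimes\id)(e)$ projects onto the vectors fixed by all the operators $\vartheta(s)^{k}\lambda_{s}\rho_{s}$. This space is spanned by the Dirac mass at the identity if $p$ divides $k$, and it is zero otherwise. Consequently,
\begin{equation*}
\varphi(r^{n}[e]) = (1 - \omega)^{n}\sum_{p\mid k}(-1)^{k}\binom{n}{k} = \frac{(1 - \omega)^{n}}{p}\sum_{\zeta^{p} = 1}(1 - \zeta)^{n}.
\end{equation*}
If $4p$ divides $n$, then $(1 - \zeta)^{n} > 0$ for all $\zeta\neq 1$. The right-hand side is then non-zero, which concludes the proof.
\end{proof}

\begin{rem}
Proposition \ref{prop:counterexample} applies to every classical discrete group with torsion. It also applies to the quantum reflection groups $H_{N}^{s+} = \widehat{\Z/s\Z}\wr_{\ast}S_{N}^{+}$ for $2\leqslant s < \infty$ and $N\geqslant 4$. Indeed, by \cite{LT} their representation category is the subcategory of $\Rep(\widehat{\Z/s\Z}\ast SU_{q}(2))$ generated by the objects $v\otimes g\otimes v$, where $v$ is the fundamental representation of $SU_{q}(2)$ and $g\in\Z/s\Z$. The bimodule category of the Q-system $v\otimes\overline{v}$ is generated by the objects $\overline{v}\otimes x\otimes v$ with $x\in\Rep(H_{N}^{s+})$, so it contains every $g$. In the presence of such torsion, the generators $\CI_{\CC}$ seem to be the appropriate ones for the strong form of the conjecture.
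\end{rem}

\begin{thebibliography}{99}

\bibitem{AdC} Y. Arano and K. De Commer, \emph{Torsion-freeness for fusion rings and tensor C*-categories}, J. Noncommut. Geom. \textbf{13} (2019).

\bibitem{AKK} Y. Arano, K. Kitamura and Y. Kubota, \emph{Tensor category equivariant KK-theory}, Adv. Math. \textbf{453} (2024), arXiv:2305.07255.

\bibitem{AS} Y. Arano and A. Skalski, \emph{On the Baum-Connes conjecture for discrete quantum groups with torsion and the quantum Rosenberg conjecture}, Proc. Amer. Math. Soc. \textbf{149} (2021), arXiv:2008.12453.

\bibitem{AB} M. F. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes II}, Ann. of Math. \textbf{88} (1968).

\bibitem{BV} T. Banica and R. Vergnioux, \emph{Growth estimates for discrete quantum groups}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{12} (2009).

\bibitem{BV2} T. Banica and R. Vergnioux, \emph{Invariants of the half-liberated orthogonal group}, Ann. Inst. Fourier \textbf{60} (2010).

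\bibitem{DPR} A. D'Andrea, C. Pinzari and S. Rossi, \emph{Polynomial growth of discrete quantum groups, topological dimension of the dual and $*$-regularity of the Fourier algebra}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem{DMN} K. De Commer, R. Martos and R. Nest, \emph{Projective representation theory for compact quantum groups and the quantum Baum-Connes assembly map}, arXiv:2112.04365.

\bibitem{DY} K. De Commer and M. Yamashita, \emph{Tannaka-Kre\u{\i}n duality for compact quantum homogeneous spaces I}, Theory Appl. Categ. \textbf{28} (2013).

\bibitem{DR} S. Doplicher and J. E. Roberts, \emph{A new duality theory for compact groups}, Invent. Math. \textbf{98} (1989).

\bibitem{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. 205, AMS, 2015.

\bibitem{FM} A. Freslon and R. Martos, \emph{Torsion and K-theory for some free wreath products}, Int. Math. Res. Not. (2020), arXiv:1710.00191.

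\bibitem{FSS} J. Fuchs, B. Schellekens and C. Schweigert, \emph{From Dynkin diagram symmetries to fixed point structures}, Comm. Math. Phys. \textbf{180} (1996).

\bibitem{Gr} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981).

\bibitem{HK} N. Higson and G. Kasparov, \emph{E-theory and KK-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001).

\bibitem{IK} M. Izumi and H. Kosaki, \emph{On a subfactor analogue of the second cohomology}, Rev. Math. Phys. \textbf{14} (2002).

\bibitem{Ja} J. C. Jantzen, \emph{Darstellungen halbeinfacher algebraischer Gruppen und zugeordnete kontravariante Formen}, Bonner Math. Schriften \textbf{67} (1973).

\bibitem{KL} D. Kazhdan and G. Lusztig, \emph{Proof of the Deligne-Langlands conjecture for Hecke algebras}, Invent. Math. \textbf{87} (1987).

\bibitem{LT} F. Lemeux and P. Tarrago, \emph{Free wreath product quantum groups: the monoidal category, approximation properties and free probability}, J. Funct. Anal. \textbf{270} (2016).

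\bibitem{Me} R. Meyer, \emph{Homological algebra in bivariant K-theory and other triangulated categories II}, Tbil. Math. J. \textbf{1} (2008).

\bibitem{MN1} R. Meyer and R. Nest, \emph{The Baum-Connes conjecture via localisation of categories}, Topology \textbf{45} (2006).

\bibitem{MN2} R. Meyer and R. Nest, \emph{An analogue of the Baum-Connes isomorphism for coactions of compact groups}, Math. Scand. \textbf{100} (2007).

\bibitem{Mi} J. Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. \textbf{2} (1968).

\bibitem{Mu} M. M\"uger, \emph{Galois theory for braided tensor categories and the modular closure}, Adv. Math. \textbf{150} (2000).

\bibitem{NT} S. Neshveyev and L. Tuset, \emph{Compact quantum groups and their representation categories}, Cours Sp\'ecialis\'es 20, SMF, 2013.

\bibitem{NY} S. Neshveyev and M. Yamashita, \emph{Drinfeld center and representation theory for monoidal categories}, Comm. Math. Phys. \textbf{345} (2016).

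\bibitem{Oz} N. Ozawa, \emph{A functional analysis proof of Gromov's polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{Pa} I. Panin, \emph{On the algebraic K-theory of twisted flag varieties}, K-Theory \textbf{8} (1994).

\bibitem{PSV} S. Popa, D. Shlyakhtenko and S. Vaes, \emph{Cohomology and $L^{2}$-Betti numbers for subfactors and quasi-regular inclusions}, Int. Math. Res. Not. (2018).

\bibitem{Sch} P. Schauenburg, \emph{The monoidal center construction and bimodules}, J. Pure Appl. Algebra \textbf{158} (2001).

\bibitem{Se} G. Segal, \emph{The representation ring of a compact Lie group}, Publ. Math. IH\'ES \textbf{34} (1968).

\bibitem{Sh} Y. Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. \textbf{192} (2004).

\bibitem{Sk} G. Skandalis, \emph{Une notion de nucl\'earit\'e en K-th\'eorie (d'apr\`es J. Cuntz)}, K-Theory \textbf{1} (1988).

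\bibitem{St} R. Steinberg, \emph{On a theorem of Pittie}, Topology \textbf{14} (1975).

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear C*-algebras}, Ann. of Math. \textbf{185} (2017).

\bibitem{Ve} R. Vergnioux, \emph{The property of rapid decay for discrete quantum groups}, J. Operator Theory \textbf{57} (2007).

\bibitem{VV} R. Vergnioux and C. Voigt, \emph{The K-theory of free quantum groups}, Math. Ann. \textbf{357} (2013).

\bibitem{Vo1} C. Voigt, \emph{The Baum-Connes conjecture for free orthogonal quantum groups}, Adv. Math. \textbf{227} (2011).

\bibitem{Vo2} C. Voigt, \emph{On the structure of quantum automorphism groups}, J. Reine Angew. Math. \textbf{732} (2017).

\end{thebibliography}

\end{document}
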